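\documentclass{amsart}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\isom}{\stackrel{\sim}{\longrightarrow}}

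\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}

\title[The absolute pro-$p$ Grothendieck conjecture]{The absolute pro-$p$ Grothendieck conjecture for $p$-adic curves with many cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every curve over a finite extension of $\Q_p$ has, after a finite extension of the base field, a dense open subscheme $U$ that satisfies the absolute Grothendieck conjecture for the maximal pro-$p$ quotient of its arithmetic fundamental group. In particular, this pro-$p$ group determines $U$ together with its base field, and its outer automorphism group is the automorphism group of the scheme $U$. No hypothesis is made on decomposition groups, ramification groups, or Hodge-Tate structures. We also show that, over any finite extension of $\Q_p$, a curve with sufficiently many general rational cusps is determined by its geometrically pro-$p$ fundamental group. A key step is a local pro-$p$ analogue of Belyi's theorem: the maximal pro-$p$ Galois group of a $p$-adic field containing $\mu_{2p}$ acts faithfully on the pro-$p$ fundamental group of a single punctured line, and it is its own normalizer among the automorphisms that fix the cusps.
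\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a prime number $p$. By an \emph{MLF} we mean a finite extension of $\Q_p$. The absolute Galois group $G_k$ of an MLF $k$ does not determine $k$ \cite{JR}, and it has many automorphisms that are not of field-theoretic origin. Kondo \cite{Ko1}, \cite{Ko2}, extending work of Hoshi and Nishio, showed that if $p$ is odd and $k/\Q_p$ is a nontrivial Galois extension, then the subgroup $\Aut(k)\subset\Out(G_k)$ has infinitely many conjugates, and that automorphisms of $G_k$ can destroy the Hodge-Tate property of a Lubin-Tate representation. Such automorphisms are what separates the \emph{absolute} anabelian geometry of $p$-adic curves from the \emph{relative} theory. The present paper concerns the question of how much of the fundamental group of a curve is needed to eliminate them.

For a hyperbolic curve $U$ over $k$, let $\Delta_U$ be the maximal pro-$p$ quotient of the geometric fundamental group. The \emph{geometrically pro-$p$ fundamental group} is the resulting extension
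\[
1\longrightarrow\Delta_U\longrightarrow\Pi_U^{(p)}\longrightarrow G_k\longrightarrow1.
\]
When $G_k$ is held fixed, this group suffices.

\begin{thma}[\cite{M99}, Theorem A]\label{relative}
Let $U$, $U'$ be hyperbolic curves over an MLF $k$. Then the natural map
$\Isom_k(U,U')\to\Isom_{G_k}(\Pi_U^{(p)},\Pi_{U'}^{(p)})/\Inn(\Delta_{U'})$ is bijective.
\end{thma}

When $G_k$ is not held fixed, the known theorem requires a second prime.

\begin{thma}[\cite{MT}]\label{twoprimes}
Let $\Sigma$ be a set of prime numbers that contains $p$ and has at least two elements. Then every isomorphism between the geometrically pro-$\Sigma$ fundamental groups of hyperbolic curves over MLFs arises from an isomorphism of schemes.
\end{thma}

Much less is known for $\Sigma=\{p\}$. Hoshi \cite{Ho} recovered certain invariants of the stable model of a proper curve from $\Pi_U^{(p)}$. Tsujimura \cite{Ts2} obtained an absolute theorem for curves of genus $0$ under the assumption that decomposition groups are preserved.

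Our main theorem needs no such assumption. Moreover, it discards the prime-to-$p$ part of $G_k$ as well. Write $\Pi_U^p$ and $G_k^p$ for the maximal pro-$p$ quotients of $\pi_1(U)$ and $G_k$. Call a curve $U$ over $k$ \emph{$p$-split} if $\mu_{2p}\subset k$ and $G_k$ acts on $H^1(U_{\overline k},\F_p)$ through a $p$-group. Every curve becomes $p$-split over a finite extension of $k$. If $U$ is hyperbolic and $p$-split, then $\Pi_U^p$ is an extension of $G_k^p$ by $\Delta_U$.

\begin{thma}\label{main}
Let $X$ be a proper $p$-split curve of arbitrary genus over an MLF $k$ such that $X(k)\neq\emptyset$. Then there exists a finite set $S\subset X(k)$ with the following property. For every $p$-split dense open subscheme $U\subset X\setminus S$ and every $p$-split hyperbolic curve $U'$ over any MLF $k'$, the natural map
\[
\Isom(U,U')\longrightarrow\Isom(\Pi_U^p,\Pi_{U'}^p)/\Inn(\Pi_{U'}^p)
\]
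from isomorphisms of schemes to outer isomorphisms of pro-$p$ groups is bijective. In particular, $\Aut(U)=\Out(\Pi_U^p)$.
\end{thma}

Thus one finitely presented pro-$p$ group determines both the curve and the field $k$. By contrast, its quotient $G_k^p$ is a Demushkin group, whose isomorphism class depends only on the degree of $k$ and the number of $p$-power roots of unity in $k$. As a consequence, the field-theoretic subgroup of $\Out(G_k^p)$ is characterized by a single outer representation [cf.\ Corollary \ref{characterization}].

The second theorem holds over every MLF and requires no splitting hypothesis. ``Almost all'' refers to $p$-adic measure.

\begin{thma}\label{generic}
Let $U$ be a curve of genus $g$ over an MLF $k$ with $r\geq2g+5$ cusps, all of which are $k$-rational. There exists an integer $n_0$, depending only on $g$, $r$, and $[k:\Q_p]$, such that the following holds for every $n\geq n_0$ and almost all $(x_1,\dots,x_n)\in U(k)^n$. Put $W=U\setminus\{x_1,\dots,x_n\}$. If $W'$ is a hyperbolic curve over any MLF, and the profinite groups $\Pi_W^{(p)}$ and $\Pi_{W'}^{(p)}$ are isomorphic, then the schemes $W$ and $W'$ are isomorphic.
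\end{thma}

The method of proof also removes, for MLFs, the restriction on the genus in the theorem of Tsujimura.

\begin{thma}\label{points}
Let $U$, $U'$ be arbitrary hyperbolic curves over MLFs. An isomorphism $\Pi_U^{(p)}\isom\Pi_{U'}^{(p)}$ arises from an isomorphism of schemes if and only if it maps decomposition groups of closed points to decomposition groups of closed points.
\end{thma}

Theorem \ref{generic} produces an isomorphism of curves, but it does not say that the given isomorphism of groups is geometric. To pass to Theorem \ref{main}, one must exclude automorphisms of $G_k^p$ that are arbitrarily close to the identity. This is done by the following result.

\begin{thma}\label{belyi}
Let $k\supset\mu_{2p}$ be an MLF of degree $d$, and let $t_1,\dots,t_{d+1}\in k^\times$ be distinct elements of the same valuation. Put $V=\PP^1_k\setminus\{0,t_1,\dots,t_{d+1},\infty\}$. For almost all $x\in k^\times$ whose valuation differs from that of $t_1$, the action
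\[
\rho_x\colon G_k^p\longrightarrow\Aut(\Delta_V)
\]
determined by the base point $x$ has the following properties:
\begin{enumerate}
\item It is faithful.
\item Every automorphism of $\Delta_V$ that normalizes $\rho_x(G_k^p)$ and preserves the conjugacy class of inertia groups of each cusp lies in $\rho_x(G_k^p)$.
\end{enumerate}
\end{thma}

We now outline the proofs. An isomorphism of fundamental groups preserves cusps [cf.\ \S1]. In the situation of Theorem \ref{generic}, it therefore matches the Kummer classes of the $x_i$ in a generalized Jacobian with those of points of another curve, by a map that is a priori only $\Q_p$-linear. The second curve and this map vary in a family of bounded dimension. If $n$ is large, Sard's theorem forces the map to match the tangent lines of the two curves at most of the $x_i$. A $\Q_p$-linear map that matches enough lines is semilinear, and this recovers the field. The Gauss map then recovers the curve [cf.\ \S2]. The idea of recovering a field from a curve inside its Jacobian appears, over algebraically closed fields and with different methods, in \cite{Zi}.

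For Theorem \ref{belyi} we use the weighted completion of Hain and Matsumoto \cite{HM}. We show that $G_k^p$ embeds in its weighted completion as a self-normalizing subgroup, and that the completion acts faithfully on the unipotent fundamental group of $V$ at almost every base point [cf.\ \S3]. The latter step rests on the Zariski density of iterated integrals, in the spirit of Kim \cite{Ki}. The use of weights to control automorphisms goes back to Nakamura \cite{Na}. Finally, in \S4 we choose $S$ so that $X\setminus S$ maps to $V$, and we prove that the corresponding quotient of the fundamental group is preserved.

\setcounter{section}{-1}
\section{Notational conventions}

\noindent{\bf Profinite groups}. Subgroups are closed and homomorphisms are continuous. We write $C^m$ for the terms of the closed lower central series, with $C^1$ the whole group. A profinite group is \emph{slim} if its open subgroups have trivial centralizer. It is \emph{elastic} if every nontrivial topologically finitely generated normal subgroup of an open subgroup is open.

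\medskip
\noindent{\bf MLFs}. For an MLF $k$, we write $v$ for the valuation with $v(p)=1$ and $\chi$ for the $p$-adic cyclotomic character. We use $G_k^p$ only when $\mu_{2p}\subset k$. It is then a torsion-free Demushkin group of rank $[k:\Q_p]+2$. Its open subgroups have cohomological dimension $2$, its subgroups of infinite index are free pro-$p$, and its cohomology with $p$-adic coefficients agrees with that of $G_k$. An isomorphism $G_k\isom G_{k'}$ or $G_k^p\isom G_{k'}^p$ preserves the degree over $\Q_p$ and the character $\chi$, which is given by the dualizing module [cf.\ \cite{NSW}, Chapters III, VII]. The groups $G_k$ and $G_k^p$ are slim and elastic [cf.\ \cite{M12}, \S1].

\medskip
\noindent{\bf Curves}. Curves are smooth and geometrically connected. A \emph{cusp} is a geometric point of the boundary in the smooth compactification. The \emph{type} $(g,r)$ consists of the genus and the number of cusps. If $U$ is hyperbolic, then $\Delta_U$ is slim and elastic [cf.\ \cite{M12}, \S2], and its subgroups of infinite index are free pro-$p$. If $U$ is moreover $p$-split, then the outer action on $\Delta_U$ factors through $G_k^p$. Since $\Delta_U$ is center-free, we obtain
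\begin{equation}\label{fiber}
\Pi_U^p=\Aut(\Delta_U)\times_{\Out(\Delta_U)}G_k^p,\qquad
\Pi_U^{(p)}=\Pi_U^p\times_{G_k^p}G_k.
\end{equation}

\medskip
\noindent{\bf Kummer classes}. For a semi-abelian variety $A$ over $k$, we write $V_pA$ for the rational Tate module and $\Kum\colon A(k)\to H^1(G_k,V_pA)$ for the Kummer map. Its kernel is the torsion subgroup of $A(k)$, which is finite. In particular, $(V_pA)^{G_k}=0$. By means of the exponential map and $\Kum$, we regard $\Lie A$ as a $\Q_p$-subspace of $H^1(G_k,V_pA)$. If $A$ is the generalized Jacobian of $U$, then $V_pA=\Delta_U^{\ab}\otimes\Q_p$. For $x,y\in U(k)$, the difference of the sections given by the decomposition groups of $x$ and $y$ is $\Kum(x-y)$.

\medskip
\noindent{\bf Manifolds}. A \emph{manifold} is a second countable $\Q_p$-analytic manifold. A subset is \emph{null} if it has Haar measure zero in every chart. A statement holds for \emph{almost all} points if it holds outside a null set.

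\section{The group-theoreticity of geometric subgroups and cusps}

Throughout \S1 and \S2, let $U$, $U'$ be hyperbolic curves over MLFs $k$, $k'$. We treat two cases at once:
\begin{enumerate}
\item[(a)] $\Pi=\Pi_U^{(p)}$ and $G=G_k$;
\item[(b)] $U$ and $U'$ are $p$-split, $U$ is affine, $\Pi=\Pi_U^p$, and $G=G_k^p$.
\end{enumerate}
We put $\Delta=\Delta_U$, mark the corresponding objects for $U'$ with a prime, and consider an isomorphism $\alpha\colon\Pi\isom\Pi'$. Results of the following kind are studied in \cite{M12} and \cite{Ts1}. We include a proof of the case that we need.

\begin{lem}\label{semiabsolute}
We have $\alpha(\Delta)=\Delta'$. Hence $\alpha$ induces an isomorphism $\alpha_G\colon G\isom G'$.
\end{lem}

\begin{proof}
Identify $\Pi$ with $\Pi'$, and write $q$, $q'$ for the projections to $G$, $G'$. It suffices to show that $q'(\Delta)=1$. Indeed, $\Delta'/\Delta$ is then a finitely generated normal subgroup of infinite index in $G$, hence trivial. In case (a), the finitely generated normal subgroup $q'(\Delta)$ is pro-$p$. It is therefore not open, and so it is trivial.

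Consider case (b). In $G'$ and in $\Delta'$, the normalizer of a nontrivial procyclic subgroup is procyclic: it is not open by elasticity, so it is a free pro-$p$ group with a nontrivial procyclic normal subgroup. Let $I\subset D$ be the inertia and decomposition groups of any cusp of $U$. Since $D$ acts on $I\cong\Z_p$ through the nontrivial character $\chi$, it follows that $q'(I)=1$. Next, $D\cap\Delta'$ is procyclic and contains $I$. As $D/I$ is torsion-free, we obtain $D\cap\Delta'=I$. Thus $q'$ induces an injection $j\colon q(D)\hookrightarrow G'$. Its image has cohomological dimension $2$ and is therefore open.

Suppose that $\gamma=q'(\delta)\neq1$ for some $\delta\in\Delta$. Choose an open normal subgroup $H'\subset G'$ that lies in the image of $j$ and does not contain $\gamma$. By local class field theory, $G'/H'$ acts faithfully on $\Hom(H',\Q_p)$. Choose $\xi\in\Hom(H',\Q_p)$ not fixed by $\gamma$. Put $H=j^{-1}(H')$, and let $Y\to U$ be the covering attached to $q^{-1}(H)\cap q'^{-1}(H')$. This subgroup is normalized by $\delta$. Its intersections with $D$ and $\delta D\delta^{-1}$ are the decomposition groups of two cusps $y_1$, $y_2$ of $Y$, both rational over the fixed field $K$ of $H$.

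The character $\xi\circ q'$ kills all cuspidal inertia groups. It restricts at $y_1$ and $y_2$ to the two \emph{distinct} characters $h\mapsto\xi(j(h))$ and $h\mapsto\xi(\gamma j(h)\gamma^{-1})$ of $H$. Their difference is the image of $\Kum(y_1-y_2)$ under an equivariant map $V_pJ\to\Q_p$, where $J$ is the Jacobian of the compactification of $Y$. However, Kummer classes of abelian varieties lie in the Bloch-Kato subspace $H^1_e$, and $H^1_e(K,\Q_p)=0$ [cf.\ \cite{BK}, \S3]. This is a contradiction.
\end{proof}

\begin{lem}\label{cusps}
The curves $U$ and $U'$ have the same type. There is a bijection between their cusps, equivariant with respect to $\alpha_G$, such that $\alpha$ matches the inertia groups and the decomposition groups of corresponding cusps.
\end{lem}

\begin{proof}
This is \cite{M12}, Lemma 4.5; we recall the argument. Consider an open subgroup $\Delta_1\subset\Delta$, and let $r_1$ be the number of cusps of the associated covering. Regard $\Delta_1^{\ab}\otimes\Q_p$ as a representation of a sufficiently small open subgroup of $G$. By the Weil pairing, the multiplicity of $\Q_p(1)$ as a composition factor exceeds that of $\Q_p$ by $\max(r_1-1,0)$. Hence $\alpha$ preserves affineness and the numbers $r_1$. An isomorphism that preserves these numbers preserves cuspidal inertia groups [cf.\ \cite{M07}, Theorem 1.6, (i)]. The decomposition groups are the normalizers of the inertia groups. The genus is read off from the rank of $\Delta^{\ab}$.
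\end{proof}

\begin{rem}\label{fill}
We shall use two consequences. First, rational cusps correspond to rational cusps. If we fill in a Galois-stable set of cusps of $U$ and the corresponding set of cusps of $U'$, then $\alpha$ descends to the fundamental groups of the resulting curves [which will always be hyperbolic] and matches the decomposition groups of the new points.

Second, suppose that $U$ has $r\geq3$ cusps. Their inertia groups span $r$ lines in general position in a subspace of $\Delta^{\ab}\otimes\Q_p$ of dimension $r-1$. An automorphism of $\Delta$ that fixes each cusp therefore acts on this subspace by a scalar.
\end{rem}

\section{The reconstruction of a curve and its base field from the Kummer classes of general points}

In this section we prove Theorems \ref{generic} and \ref{points}. Put $d=[k:\Q_p]$.

\begin{dfn}
Let $W$ be a $k$-vector space of dimension $h\geq2$. We call $k$-lines $\ell_1,\dots,\ell_{h+2}\subset W$ \emph{generic} if the following conditions hold. Any $h$ of them span $W$. Moreover, in coordinates for which $\ell_1,\dots,\ell_h$ are the axes and $\ell_{h+1}$ is the diagonal, we have $\ell_{h+2}=(1:c:\cdots)$ with $k=\Q_p(c)$.
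\end{dfn}

Suppose that a curve maps to the projective space $\PP(W)$ of lines in $W$, and that its image lies in no hyperplane. Then almost all $(h+2)$-tuples of rational points give generic lines. Indeed, $c$ is a nonconstant rational function of the tuple, and the proper subextensions of $k/\Q_p$ form a null subset of $k$.

\begin{lem}\label{semilinear}
Let $k'$ be an MLF of degree $d$, and let $W$, $W'$ be vector spaces of dimension $h\geq2$ over $k$, $k'$. Let $H$ be a $\Q_p$-vector space containing $W$, and let $\iota\colon W'\to H$ be a $\Q_p$-linear injection. Suppose that $\ell_i\subset\iota(\ell_i')$ for generic $k$-lines $\ell_1,\dots,\ell_{h+2}\subset W$ and some $k'$-lines $\ell_i'\subset W'$. Then $\iota(W')=W$, and $\iota$ is semilinear with respect to a unique field isomorphism $k'\isom k$.
\end{lem}

\begin{proof}
Comparing dimensions gives $\iota(\ell_i')=\ell_i$ and then $\iota(W')=W$. In particular, any $h$ of the $\ell_i'$ span $W'$. On both sides, take the first $h$ lines as axes and the next line as the diagonal. Then $\iota=(\sigma,\dots,\sigma)$ for a $\Q_p$-linear bijection $\sigma\colon k'\to k$. After rescaling the coordinates, $\sigma(1)=1$. Write $\ell'_{h+2}=(1:c':\cdots)$. Then $\sigma(c'y)=c\sigma(y)$ for all $y\in k'$. Thus $\sigma^{-1}(F(c))=F(c')$ for every polynomial $F$ over $\Q_p$. Since $k=\Q_p[c]$, the map $\sigma^{-1}$ is a ring homomorphism.
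\end{proof}

\begin{lem}\label{sard}
Let $Y$ be a manifold, $Y'\to\cM$ a submersion of manifolds, and $H$ a finite-dimensional $\Q_p$-vector space. Let $\kappa\colon Y\to H$ and $\kappa'\colon Y'\to H$ be analytic maps. Then almost all $(y_1,\dots,y_n)\in Y^n$ have the following property. If $y_1',\dots,y_n'$ lie in a single fiber $Y'_m$, and $\kappa(y_i)=\kappa'(y_i')$ for all $i$, then
\[
d\kappa(T_{y_i}Y)\subset d\kappa'(T_{y_i'}Y'_m)
\]
for all but at most $\dim\cM$ indices $i$.
\end{lem}

\begin{proof}
The tuples $(m,(y_i),(y_i'))$ with $y_i'\in Y'_m$ and $\kappa(y_i)=\kappa'(y_i')$ form an analytic subset $Z$ of a manifold. Locally, $Z$ is the set of $\Q_p$-points of an affinoid. By noetherian induction, $Z$ is a countable union of submanifolds on each of which the projection to $Y^n$ has constant rank. The submanifolds on which it is not a submersion have null image.

Take $(y_i)$ outside these images and a point of $Z$ above it. The tangent space $\Theta$ of a submanifold of our collection through this point surjects onto $\bigoplus_iT_{y_i}Y$. Hence the image of $\Ker(\Theta\to T_m\cM)$ has codimension at most $\dim\cM$. This image is contained in $\bigoplus_i(d\kappa)^{-1}(d\kappa'(T_{y_i'}Y'_m))$. The lemma follows.
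\end{proof}

Until the end of the proof of Theorem \ref{reconstruction}, suppose that $U$ is of type $(g,r)$ with $r\geq2g+5$, and that all its cusps are rational. Write $U=X\setminus C$ with $X$ proper, and put
\[
h=g+r-1,\qquad e=2g-2+r.
\]
The generalized Jacobian $A$ has dimension $h$. It is an extension of the Jacobian of $X$ by a split torus $T$, whose cocharacter group $X_*(T)$ has rank $r-1$. Put $H=H^1(G,V_pA)$. Let $A^0\cong\Z_p^{dh}$ be a small open subgroup of $A(k)$. Then
\begin{equation}\label{lattice}
A^0\times\{y(p)\mid y\in X_*(T)\}\subset A(k)
\end{equation}
is open and cocompact, hence of finite index. The Kummer map thus embeds $\Lie A\oplus(X_*(T)\otimes\Q_p)$ in $H$. For $y\in X_*(T)$, let $H_y\subset H$ be the image of $H^1(G,\Q_p(1))$ under $y$. Then $H_y\cap\Lie A=\Lie y(\Gm)$.

The space $\Lie A$ is dual to $H^0(X,\Omega^1(C))$. As $e\geq2g+1$, the linear system of $\Omega^1(C)$ gives an embedding of degree $e$,
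\[
X\hookrightarrow\PP(\Lie A),\qquad x\mapsto\ell_x.
\]
For $x\in U$, the line $\ell_x$ is the tangent line at $x$ to the Albanese image of $U$. For a cusp $s$, it is spanned by the residue at $s$. In other words, $\ell_s=H_{y_s}\cap\Lie A$, where $y_s$ is the cocharacter that corresponds to the inertia group of $s$.

\begin{lem}\label{exceptional}
There are only countably many pairs of distinct points $x,x'\in U(k)$ such that $x-x'$ is torsion in $A/y(\Gm)$ for some $y\in X_*(T)$.
\end{lem}

\begin{proof}
We may fix $y\neq0$ and the order of the torsion point. The invariant differentials of $A/y(\Gm)$ form a hyperplane $\Omega_y\subset H^0(X,\Omega^1(C))$. They map $X$ onto a nondegenerate curve in $\PP^{h-2}$, which has degree at least $h-2$. Since $r\geq5$, we have $2(h-2)>e$, so this map is birational.

If there were infinitely many pairs, then over $\overline k$ there would be an irreducible curve in $U\times U$, other than the diagonal, on which $x-x'$ is constant in $A/y(\Gm)$. Every form in $\Omega_y$ would have the same pull-back under the two projections. Both projections would then be dominant, and they would agree after composition with the above birational map. This is impossible.
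\end{proof}

\begin{thm}\label{reconstruction}
Put $\mu=d(3g-3+r)+(dh+r)(d+2)(2g+r-1)$, and let $n\geq\mu+e^2+1$. Then almost all $(x_1,\dots,x_n)\in U(k)^n$ have the following property. Let $k'$, $U'$, and $\alpha\colon\Pi\isom\Pi'$ be arbitrary data as in \S1. Suppose that $\alpha$ maps a decomposition group of each $x_i$ to a decomposition group of a point $x_i'\in U'(k')$. Then there is an isomorphism of schemes $\psi\colon U\isom U'$ that maps each $x_i$ to $x_i'$ and induces the same bijection of cusps as $\alpha$.
\end{thm}

\begin{proof}
\emph{Step 1: the choice of the points.} We first construct a family of bounded dimension that accounts for all possible $U'$ and $\alpha$. Fix $x_*\in U(k)$, and define $\kappa\colon U(k)\to H$ by $\kappa(x)=\Kum(x-x_*)$. This map is analytic, and its differential at $x$ has image $\ell_x$.

Let $k'$ be one of the finitely many MLFs of degree $d$. Since $r>2g+2$, the moduli stack $M_{g,r}$ is a smooth variety. Let $U'_b$, $A'_b$ be the affine curve and the generalized Jacobian attached to $b\in M_{g,r}(k')$. Cover $M_{g,r}(k')$ by countably many open sets $B$ over each of which we have
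\begin{itemize}
\item an analytic section $b\mapsto x'_*(b)\in U'_b(k')$, and
\item an analytic family of open embeddings of groups $\Z_p^{dh}\hookrightarrow A'_b(k')$, given by the relative exponential map.
\end{itemize}
The subgroup $\Z_p^{dh}\times\Z^{r-1}$ of \eqref{lattice} has finite index in $A'_b(k')$. Its inclusion in $\Q_p^{dh+r-1}$ therefore extends uniquely to a homomorphism $\log_b\colon A'_b(k')\to\Q_p^{dh+r-1}$. Every continuous homomorphism $A'_b(k')\to H$ factors linearly through $\log_b$. Moreover, $\log_b(a)$ is analytic in $(b,a)$, because the condition that a given multiple of $a$ lie in a given coset of $\Z_p^{dh}$ in \eqref{lattice} is open.

Let $\cM$ be the disjoint union, over all $k'$ and $B$, of the manifolds $B\times\Hom(\Q_p^{dh+r-1},H)\times H$. The Euler characteristic formula gives $\dim H\leq(d+2)(2g+r-1)$, so $\dim\cM\leq\mu$. Let $Y'\to\cM$ be the family with fiber $U'_b(k')$ over $(b,\lambda,w)$, and put
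\[
\kappa'(x')=\lambda(\log_b(x'-x'_*(b)))+w.
\]
Almost all tuples $(x_i)$ satisfy the conclusion of Lemma \ref{sard} for these data, together with the following conditions:
\begin{enumerate}
\item[(i)] any $h+2$ of the lines $\ell_{x_i}$ are generic;
\item[(ii)] the $x_i$ are distinct, and no nonzero divisor of degree $0$ supported on them is torsion in $A$;
\item[(iii)] no $x_i$ occurs in a pair of Lemma \ref{exceptional}.
\end{enumerate}
Fix such a tuple.

\emph{Step 2: the construction of $\psi$.} Let $U'=X'\setminus C'$, $\alpha$, and $x_i'$ be given. By \S1, the field $k'$ has degree $d$, and $U'$ is of type $(g,r)$ with rational cusps. The isomorphism $\alpha^{-1}$ induces a $\Q_p$-linear isomorphism $\iota\colon H'\isom H$ such that
\begin{equation}\label{kummer}
\iota(\Kum(x_i'-x_j'))=\Kum(x_i-x_j).
\end{equation}
Thus there is a point $(b,\lambda,w)\in\cM$ with $U'_b=U'$, $\lambda\circ\log_b=\iota\circ\Kum$, and $\kappa'(x_i')=\kappa(x_i)$ for all $i$. Call $i$ \emph{good} if $\ell_{x_i}\subset\iota(\ell_{x_i'})$; equality then holds. By Lemma \ref{sard}, there are at least $e^2+1$ good indices. Note that $e^2+1\geq\max(h+2,r+1)$.

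By (i) and Lemma \ref{semilinear}, the map $\iota$ restricts to a semilinear isomorphism $\Lie A'\isom\Lie A$ over a field isomorphism $k'\isom k$. This identifies the two projective spaces. The curves $X$ and $X'$ are irreducible of degree $e$ and have more than $e^2$ points in common, so they coincide. We obtain $\psi\colon X\isom X'$ with $\psi(x_i)=x_i'$ for all good $i$. If $s$, $s'$ are corresponding cusps, then $\iota(H'_{y_{s'}})=H_{y_s}$. Hence $\iota(\ell_{s'})=\ell_s$, that is, $\psi(s)=s'$. In particular, $\psi(U)=U'$.

\emph{Step 3: the remaining points.} Use $\psi$ to identify $U'$ with $U$. Now $\alpha$ is an automorphism that fixes each cusp. By Remark \ref{fill}, $\iota$ preserves every $H_y$. On $\Lie A$, the map $\iota$ is $k$-linear and fixes every line $\ell_x$, so it is a scalar. By \eqref{kummer}, $\iota$ fixes the Kummer classes of the divisors of degree $0$ supported on the good points. These divisors form a group of rank at least $r$, so a nonzero one lies in $A^0$. Its class in $\Lie A$ is nonzero by (ii). Hence $\iota$ is the identity on $\Lie A$.

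Let $i$ be arbitrary and $j$ good. Write $a(x_i'-x_j)=z+y(p)$ with $a\geq1$, $z\in A^0$, and $y\in X_*(T)$. By \eqref{kummer},
\[
a\Kum(x_i-x_i')=(\iota-1)\Kum(y(p))\in H_y.
\]
Thus $x_i-x_i'$ has trivial Kummer class in $A/y(\Gm)$, and so it is torsion there. Condition (iii) gives $x_i'=x_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Take $n_0=\mu+e^2+1$. Fill in the cusps $x_i$ of $W$ and the corresponding cusps of $W'$ [cf.\ Remark \ref{fill}], and apply Theorem \ref{reconstruction} in case (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
The condition is clearly necessary. Suppose that $\alpha$ satisfies it. By Theorem \ref{relative}, it suffices to show that $\alpha_G$ is induced by an isomorphism between $\overline{k'}$ and $\overline k$ over $\Q_p$. Since $G_{\Q_p}$ is slim, this may be checked on an open subgroup. We may therefore pass to corresponding coverings and assume that the genus $g$ is at least $2$. Let $J$, $J'$ be the Jacobians of the compactifications. By Lemma \ref{cusps}, $\alpha$ induces $V_pJ\isom V_pJ'$.

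Let $K/k$ be a finite Galois extension with $U(K)\neq\emptyset$, and let $K'/k'$ correspond to it. We obtain $\iota_K\colon H^1(G_{K'},V_pJ')\isom H^1(G_K,V_pJ)$. For corresponding base points, the Kummer image of $U(K)$ lies in the image under $\iota_K$ of the Kummer image of $U'(K')$. Apply Lemma \ref{sard} with $\cM$ a point and $n=g+2$, and then Lemma \ref{semilinear} to the lines given by the canonical map. It follows that $\iota_K$ maps $\Lie J'_{K'}$ onto $\Lie J_K$, semilinearly with respect to a unique isomorphism $\sigma_K\colon K'\isom K$. The $\iota_K$ are compatible with restriction and with the Galois actions. By uniqueness, so are the $\sigma_K$. Their union is the required isomorphism.
\end{proof}

\section{Faithful and self-normalizing Galois actions in genus zero}

In this section we prove Theorem \ref{belyi}. Let $k\supset\mu_{2p}$ have degree $d$. Put $G=G_k^p$, $\Gamma=\chi(G)\cong\Z_p$, and $N=\Ker(\chi\colon G\to\Gamma)$.

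Call a finite-dimensional $\Q_p$-representation $W$ of $G$ \emph{weighted} if it has a finite decreasing filtration by subrepresentations $W^j$ such that $W^j/W^{j+1}$ is a sum of copies of $\Q_p(j)$. The Tannaka group $\cG$ of the weighted representations is the weighted completion of $G$. We recall its structure from \cite{HM}. It is an extension of $\Gm$ by a prounipotent group $\cU$, and the natural map $G\to\cG(\Q_p)$ lifts $\chi$ and has Zariski dense image. The extension splits, and any two splittings are conjugate under $\cU(\Q_p)$. We fix a splitting and a basis of $\Z_p(1)$. Then $\Lie\cU$ is the completion of a graded Lie algebra $\fu=\bigoplus_{j\geq1}\fu_j$. The part of degree $j$ of its abelianization is
\[
E_j=H^1(G,\Q_p(j))^\vee,
\]
and the part of $H^2(\fu)$ that corresponds to degree $j\geq2$ embeds in $H^2(G,\Q_p(j))$. The latter group vanishes by local duality. Hence $\fu$ is \emph{free}. We have $\dim E_1=d+1$ and $\dim E_j=d$ for $j\geq2$. Choose free generators
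\[
\nu\in\fu_1,\qquad e_{j,i}\in\fu_j\quad(j\geq1,\ 1\leq i\leq d),
\]
where $\nu\in E_1$ is the functional given on Kummer classes by the valuation $v$.

\begin{prop}\label{selfnormalizing}
The map $G\to\cG(\Q_p)$ is injective, and its image is its own normalizer.
\end{prop}

\begin{proof}
Put $\Lambda=\Z_p[[\Gamma]]$ and $M=N^{\ab}$. By a theorem of Iwasawa, $M\cong\Lambda^d\oplus\Z_p(1)$ [cf.\ \cite{NSW}, Chapter XI, \S2]. For $j\geq1$ we have $H^1(G,\Q_p(j))=\Hom_\Gamma(M,\Q_p(j))$. Thus the map $M\to E_j$ induced by $N\to\cU(\Q_p)$ is specialization at $\chi^j$. The image $M_j$ of $M$ in $E_{\leq j}=E_1\oplus\dots\oplus E_j$ is therefore a full lattice. A nonzero element of $\Lambda$ vanishes at only finitely many characters, and $\Z_p(1)$ injects into $E_1$. Hence $M=\varprojlim M_j$.

Write $L_m(-)$ for the part of bracket length $m$ of a free Lie algebra. Taking commutators gives maps
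\[
\varprojlim_jL_m(M_j)\twoheadrightarrow C^mN/C^{m+1}N\longrightarrow(C^m\cU/C^{m+1}\cU)(\Q_p)=\varprojlim_jL_m(E_{\leq j}).
\]
The composite is injective, so the first map is bijective and the second is injective. By induction, the inverse image of $C^m\cU(\Q_p)$ in $N$ is $C^mN$. Hence $N$, and so also $G$, injects into $\cG(\Q_p)$.

Let $g\in\cG(\Q_p)$ normalize $G$, and let $t\in\Q_p^\times$ be its image in $\Gm$. Conjugation by $g$ acts $\Lambda$-linearly on $M$, and it acts on $E_j$ by $t^j$. A diagonal entry $f\in\Lambda$ of its matrix on $M/\Z_p(1)\cong\Lambda^d$ thus satisfies $\chi^j(f)=t^j$ for all $j\geq2$. The coproduct of $f$ agrees with $f\otimes f$ at all the characters $(\chi^i,\chi^j)$ with $i,j\geq2$, so the two are equal. A nonzero element of $\Lambda$ with this property belongs to $\Gamma$, as one sees in the finite group rings. Hence $t\in\Gamma$. After multiplying $g$ by an element of $G$, we may assume that $g\in\cU(\Q_p)$.

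Suppose that $g\in C^m\cU(\Q_p)$, and let $g_j\in L_m(E_{\leq j})$ be its class. Commutators of $g$ with elements of $N$ lie in $N\cap C^{m+1}\cU(\Q_p)=C^{m+1}N$. Thus $[g_j,M_j]\subset L_{m+1}(M_j)$. If $g_j\notin L_m(M_j)$, then a suitable multiple of $g_j$ reduces to a nonzero central element of the free Lie algebra on $M_j/pM_j$. This is impossible, because $M_j$ has rank at least $2$. So $g_j\in L_m(M_j)$ for all $j$, and $g$ may be multiplied by an element of $N$ so as to lie in $C^{m+1}\cU(\Q_p)$. By induction and the compactness of $N$, we conclude that $g\in N$.
\end{proof}

Let $V$ be as in Theorem \ref{belyi}, and put $t_0=0$. For $b,x\in V(k)$, let $P(b,x)$ be the space of $\Q_p$-prounipotent \'etale paths from $b$ to $x$ on $V_{\overline k}$. Its coordinate ring is a union of weighted representations, so $\cG$ acts on it. Fix $b$ with $v(b)\neq v(t_1)$, and put $\cP=P(b,b)$. Then $\Lie\cP$ is the completion of the free graded Lie algebra $\fp$ on elements $\xi_0,\dots,\xi_{d+1}$ of degree $1$, where $\xi_i$ is the homology class of the inertia generator at $t_i$. Write $\theta_b\colon\fu\to\Der(\fp)$ for the action.

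The torus $\Gm$ fixes a unique path $\pi_x\in P(b,x)$. The formula $u(\pi_x)=\pi_xC_x(u)$ defines a $\Gm$-equivariant cocycle $C_x\colon\cU\to\cP$, with derivative $c_x\colon\fu\to\fp$. If we identify $P(x,x)$ with $\cP$ by means of $\pi_x$, then the action of $\fu$ at the base point $x$ becomes
\[
\theta_x=\theta_b+\ad\circ\,c_x.
\]
In degree $1$, the cocycle $c_x$ is given by the Kummer classes of the $(x-t_i)/(b-t_i)$. Thus, up to a common sign that plays no role,
\begin{equation}\label{valuation}
c_x(\nu)=\sum_iv\Bigl(\frac{x-t_i}{b-t_i}\Bigr)\xi_i.
\end{equation}
In particular, $c_x(\nu)=0$ for $x$ near $b$.

Since $\fu$ is free, a graded cocycle $c\colon\fu\to\fp$ may be prescribed arbitrarily on the generators. The graded cocycles with $c(\nu)=0$, taken modulo degrees greater than $m$, therefore form an affine space
\[
Z_m=\prod_{j\leq m}\fp_j^{\,d}.
\]
Its dimension is $d\dim\cP_m$, where $\cP_m=\cP/C^{m+1}\cP$. Let $Z_m^{\mathrm{bad}}\subset Z_m$ be the Zariski closed set on which $\theta_b+\ad\circ\,c$ fails to be injective in some degree $\leq m$.

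\begin{lem}\label{degeneration}
We have $Z_m^{\mathrm{bad}}\neq Z_m$.
\end{lem}

\begin{proof}
The preceding construction also applies to a tangential base point at $t_i$. There the action of $\fu$ kills $\xi_i$, and \eqref{valuation} holds with $x=t_i$, apart from the coefficient of $\xi_i$. Consequently,
\[
\theta_b(\nu)(\xi_i)=-\sum_{j\neq i}v\Bigl(\frac{t_i-t_j}{b-t_j}\Bigr)[\xi_j,\xi_i].
\]
For $i\geq1$, the coefficient of $[\xi_0,\xi_i]$ is a nonzero number $w$ that does not depend on $i$.

For $\lambda\in\Q_p^\times$, let $R_\lambda$ be the automorphism of $\fp$ that multiplies $\xi_0$ by $\lambda$ and fixes the other $\xi_i$. Define $c\in Z_m$ by
\[
c(e_{j,i})=\lambda^{m+2}(\ad\xi_{d+1})^{j-1}(\xi_i),
\]
and put $\theta(u)=R_\lambda(\theta_b(u)+\ad c(u))R_\lambda^{-1}$. For $j\leq m$, the derivation $R_\lambda\theta_b(e_{j,i})R_\lambda^{-1}$ is a Laurent polynomial in $\lambda$ of degree at most $m+1$. Hence, as $|\lambda|\to\infty$,
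\[
(w\lambda)^{-1}\theta(\nu)\longrightarrow\ad\xi_0,\qquad
\lambda^{-m-2}\theta(e_{j,i})\longrightarrow\ad\bigl((\ad\xi_{d+1})^{j-1}\xi_i\bigr).
\]
By Lazard's elimination theorem, $\xi_0$ and the elements $(\ad\xi_{d+1})^{j-1}\xi_i$ with $1\leq i\leq d$ freely generate a Lie subalgebra of $\fp$. Since $\fp$ is center-free, the limit homomorphism is injective in degrees $\leq m$. Rescaling the free generators is an automorphism of $\fu$, and injectivity is an open condition. So $c\notin Z_m^{\mathrm{bad}}$ when $|\lambda|$ is large.
\end{proof}

To show that actual points of $V$ avoid $Z_m^{\mathrm{bad}}$, we use three results of $p$-adic Hodge theory.
\begin{enumerate}
\item[(H1)] Weighted representations are ordinary, hence semistable \cite{PR}.
\item[(H2)] The universal prounipotent local system on $V$ based at $b$ is de Rham, and its associated filtered connection is the universal prounipotent connection. On fibers, $D_{\dR}(P(b,x))$ is the de Rham path space, compatibly with Hodge filtrations and composition of paths [cf.\ the comparison theorem in \cite{Be}, \S1].
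\item[(H3)] Suppose that the connection associated with a de Rham local system on a closed disc over $k$ has a basis of horizontal sections. Then parallel transport between any two $k$-points is induced by an isomorphism between the $(\varphi,N,G_k)$-modules of the two fibers [cf.\ \cite{Sh}; see also \cite{BS}, \S3].
\end{enumerate}

\begin{prop}\label{faithful}
For almost all $x\in k^\times$ with $v(x)\neq v(t_1)$, the group $\cG$ acts faithfully on $P(x,x)$.
\end{prop}

\begin{proof}
The kernel of the action lies in $\cU$, since $\Gm$ acts faithfully on the abelianization. It therefore suffices to show that, for each $b$ as above and each $m$, we have $c_x\notin Z_m^{\mathrm{bad}}$ for almost all $x$ in some neighborhood of $b$.

We use the $p$-adic period point of \cite{De} and \cite{CU}. Fix a branch of the logarithm. For a weighted representation $W$, the filtration $D_{\dR}(W^j)$ has two functorial splittings. One is given by the Hodge filtration. The other is given by the eigenspaces of Frobenius on $D_{\mathrm{st}}(W)$ [cf.\ (H1)]. Combined with the $\Gm$-grading of $W$, they give two isomorphisms of tensor functors
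\[
s_H,s_\varphi\colon W\otimes_{\Q_p}k\isom D_{\dR}(W)
\]
that agree on graded quotients. Hence $\eta=s_H^{-1}s_\varphi$ is an element of $\cU(k)$. Integrating a cocycle and evaluating it at $\eta$ defines a morphism of $\Q_p$-varieties
\[
\epsilon\colon Z_m\longrightarrow\Res_{k/\Q_p}(\cP_{m,k}),\qquad\epsilon(c_x)=C_x(\eta).
\]
Both sides are irreducible of dimension $d\dim\cP_m$. By Lemma \ref{degeneration}, some nonzero regular function $F$ on the target vanishes on $\epsilon(Z_m^{\mathrm{bad}})$.

By the definition of $\eta$, we have $s_\varphi(\pi_x)=s_H(\pi_x)\,s_H(C_x(\eta))$. Here $s_H(\pi_x)$ is the unique de Rham path in the zeroth step of the Hodge filtration. In genus $0$, this is the path given by the standard trivialization of the universal connection, whose connection form is, up to sign, $\sum_i\xi_i\,dz/(z-t_i)$ [cf.\ \cite{De}, \S12]. On the other hand, $s_\varphi(\pi_x)$ is the unique path fixed by Frobenius. By (H2) and (H3), modulo $C^{m+1}$ it is parallel transport from $b$ to $x$ whenever $x$ lies in a small disc about $b$. Thus, on this disc, $\epsilon(c_x)$ is the truncated generating series of the iterated integrals from $b$ to $x$ of the forms $dz/(z-t_i)$.

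These iterated integrals are linearly independent \cite{Ch}. Equivalently, pull-back embeds the coordinate ring of $\cP_{m,k}$ in $k[[x-b]]$. Take the tensor product over all embeddings $\tau\colon k\to\overline\Q_p$. The $\tau(x-b)$ are linear coordinates on $k\otimes_{\Q_p}\overline\Q_p$, so $F(\epsilon(c_x))$ is a nonzero convergent power series in the $\Q_p$-coordinates of $x-b$. Its zero set is null, and it contains every $x$ in the disc with $c_x\in Z_m^{\mathrm{bad}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{belyi}]
Take $x$ as in Proposition \ref{faithful}. Assertion (1) follows from Proposition \ref{selfnormalizing}. The free pro-$p$ group $\Delta_V$ embeds in its prounipotent completion $P(x,x)$. We may thus regard both $\Aut(\Delta_V)$ and $\cG(\Q_p)$ as groups of automorphisms of $P(x,x)$.

Let $a$ be as in assertion (2). It normalizes the Zariski closure $\cG$ of $G$. Since the splittings of $\cG\to\Gm$ are conjugate, there exists $u\in\cU(\Q_p)$ such that $ua$ commutes with $\Gm$. Then $ua$ is a graded automorphism of $\fp$, so it is determined by its action on $\fp_1$. By Remark \ref{fill}, this action is a scalar. Hence $ua\in\Gm(\Q_p)$, and $a\in\cG(\Q_p)$. Proposition \ref{selfnormalizing} now gives $a\in G$.
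\end{proof}

\section{The geometricity of isomorphisms between pro-$p$ arithmetic fundamental groups}

In this section, let $X$ be as in Theorem \ref{main}, of genus $g$. Put $d=[k:\Q_p]\geq2$ and $G=G_k^p$. Fix $V$ and $x$ that satisfy the conclusions of Theorem \ref{belyi}.

We first construct $S$. The set $X(k)$ is infinite. Choose $m\geq2g+1$ prime to $p$, and choose $m$ distinct rational points. Their sum moves in a base-point-free linear system, so it is a fiber of a morphism $f\colon X\to\PP^1_k$ of degree $m$. By the inverse function theorem, all fibers over some nonempty open subset of $\PP^1(k)$ consist of $m$ distinct rational points. After composing $f$ with an automorphism of $\PP^1_k$, we may assume that this open set contains $x$ and the cusps of $V$. Choose $\widetilde x\in f^{-1}(x)$, and put
\[
U_1=f^{-1}(V)\setminus\{\widetilde x\}.
\]
This curve has $m(d+3)+1\geq2g+5$ cusps, all of which are rational, and it is $p$-split. Choose $x_1,\dots,x_n\in U_1(k)$ as in Theorem \ref{reconstruction}, case (b), and set
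\[
S=(X\setminus U_1)\cup\{x_1,\dots,x_n\}.
\]
The index of the image of $f_*\colon\Delta_{U_1}\to\Delta_V$ is a power of $p$ that divides $m$. Hence $f_*$ is surjective.

\begin{prop}\label{inner}
Let $\beta$ be an automorphism of $\Pi_{U_1}^p$ that fixes each cusp. Then $\beta_G$ is an inner automorphism of $G$.
\end{prop}

\begin{proof}
Put $R=\Ker(f_*\colon\Delta_{U_1}\to\Delta_V)$. We claim that $\beta(R)=R$. Since $\Delta_V$ is free,
\[
R/[R,\Delta_{U_1}]=\Ker(\Delta_{U_1}^{\ab}\to\Delta_V^{\ab}).
\]
This is a lattice in a Hodge-Tate representation with weights in $\{0,1\}$, where $\Q_p(1)$ has weight $1$. The quotient $C^j\Delta_V/C^{j+1}\Delta_V$ is a sum of copies of $\Z_p(j)$.

Since $\chi\circ\beta_G=\chi$, both $f_*$ and $f_*\circ\beta$ induce $G$-equivariant maps $\Delta_{U_1}^{\ab}\to\Delta_V^{\ab}$. By Remark \ref{fill}, $\beta$ acts on the span of the inertia groups by a scalar $u$. So $f_*\circ\beta-uf_*$ factors through the Tate module of the Jacobian $J$ of $X$. By the Weil pairing, $\Hom_G(V_pJ,\Q_p(1))=(V_pJ)^G=0$. Thus $f_*\circ\beta=uf_*$ on abelianizations, and $f_*(\beta(R))\subset C^2\Delta_V$.

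Suppose that $f_*(\beta(R))\subset C^j\Delta_V$ for some $j\geq2$. We obtain a $G$-equivariant map
\[
R/[R,\Delta_{U_1}]\longrightarrow C^j\Delta_V/C^{j+1}\Delta_V,
\]
which vanishes by comparison of Hodge-Tate weights. By induction, $f_*(\beta(R))=1$. Applying the same argument to $\beta^{-1}$ proves the claim.

Hence $\beta$ descends to an automorphism of $\Pi_V^p$. This automorphism fixes each cusp of $V$. Since $\beta$ fixes the cusp $\widetilde x$, it also preserves the conjugacy class of the decomposition group of $x$. After composing it with an inner automorphism, we may assume that it preserves both factors of $\Pi_V^p=\Delta_V\rtimes_{\rho_x}G$. Its restriction $a$ to $\Delta_V$ then satisfies
\[
a\rho_x(\gamma)a^{-1}=\rho_x(\beta_G(\gamma))\qquad(\gamma\in G).
\]
By Theorem \ref{belyi}, (2), we have $a=\rho_x(\gamma_0)$ for some $\gamma_0\in G$. By Theorem \ref{belyi}, (1), $\beta_G$ is conjugation by $\gamma_0$.
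\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with surjectivity. Let $\alpha\colon\Pi_U^p\isom\Pi_{U'}^p$ be an isomorphism. Since $U$ is affine, \S1 applies. Fill in the points of $U_1\setminus U$ and the corresponding cusps of $U'$. We obtain a $p$-split curve $U_1'\supset U'$ and an isomorphism $\alpha_1\colon\Pi_{U_1}^p\isom\Pi_{U_1'}^p$ that maps the decomposition groups of the $x_i$ to decomposition groups of rational points. Theorem \ref{reconstruction} gives an isomorphism $\psi\colon U_1\isom U_1'$ such that $\psi_*^{-1}\circ\alpha_1$ fixes each cusp. By Proposition \ref{inner}, $\alpha_G$ agrees up to an inner automorphism with the isomorphism induced by the field isomorphism $k'\isom k$ that underlies $\psi$.

We may therefore assume that $k'=k$ and $\alpha_G=\mathrm{id}$. By \eqref{fiber}, $\alpha$ lifts to an isomorphism $\Pi_U^{(p)}\isom\Pi_{U'}^{(p)}$ over $G_k$. By Theorem \ref{relative}, it arises from an isomorphism $U\isom U'$.

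For injectivity, let $\sigma$ be an automorphism of the scheme $U$ that induces an inner automorphism of $\Pi_U^p$. Its action on the constant field $k$ induces the identity on $G^{\ab}$. By local class field theory, $\sigma$ fixes the principal units of $k$, and hence it fixes $k$. Thus $\sigma$ induces an automorphism of $\Pi_U^p$ over $G$. As $G$ is center-free, this automorphism is conjugation by an element of $\Delta_U$. By \eqref{fiber} and Theorem \ref{relative}, we conclude that $\sigma=\mathrm{id}$.
\end{proof}

The known characterizations of the field-theoretic subgroup of $\Out(G_k)$ recalled in \cite{Ko1}, Theorem A, involve all Hodge-Tate representations, the whole ramification filtration, or the completion of $\overline k$. For $G_k^p$, one outer action on a free pro-$p$ group of finite rank is enough.

\begin{cor}\label{characterization}
Let $k\supset\mu_{2p}$ be an MLF. There is a hyperbolic curve $U\subset\PP^1_k$ with rational cusps that has the following property. For every MLF $k'\supset\mu_{2p}$, an isomorphism $G_{k'}^p\isom G_k^p$ is induced by a field isomorphism if and only if its composite with $G_k^p\to\Out(\Delta_U)$ is isomorphic to the outer representation of some $p$-split hyperbolic curve over $k'$.
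\end{cor}

\begin{proof}
Take $U=\PP^1_k\setminus S$ as in Theorem \ref{main}. Necessity is clear. Conversely, by \eqref{fiber}, an isomorphism of outer representations gives an isomorphism of the groups $\Pi^p$ that lifts the given isomorphism. It is geometric by Theorem \ref{main}.
\end{proof}

\begin{rem}
The number of points of $S$ is bounded by a polynomial in $g$ and $d$, but the points are obtained by avoiding null sets and are not explicit. Theorems \ref{main} and \ref{generic} make no assertion about proper curves or curves with few cusps. Moreover, Theorem \ref{generic} asserts only that the curves are isomorphic. We do not claim that every isomorphism of the groups $\Pi^{(p)}$ is geometric on the whole of $G_k$.
\end{rem}

\end{document}
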